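\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\mf}{\mathrm{mf}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}}

\title{Optimal energy convergence and the superfluid--Mott transition
for the Bose--Hubbard model with large coordination number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

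\begin{abstract}
We study the Bose--Hubbard model on regular graphs of degree $z$. Farhat,
P\'erice and Petrat showed that its ground state energy per site tends to the
Gutzwiller mean-field energy as $z\to\infty$. We prove that the error is of
order exactly $1/z$, uniformly over all regular graphs. We then show that the
mean-field phase diagram is correct as well. Inside the mean-field Mott lobes,
the model is a Mott insulator on every regular graph. At every point with
positive hopping outside the closed lobes, it has Bose--Einstein condensation in
the thermodynamic limit, in the sense of spontaneous symmetry breaking, on
$\Z^d$ with $d$ large and on $\Z^3$ with a large finite hopping range. The order
parameter converges to its mean-field value. The proof of condensation combines
a Lee--Yang property of the ground state with an infrared bound that needs no
reflection positivity.
\end{abstract}

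\section{Introduction}

\subsection{Context}

Lattice bosons with on-site repulsion are expected to form a Mott insulator or a
superfluid at zero temperature, depending on the hopping amplitude and the
chemical potential. The standard picture, due to Fisher, Weichman, Grinstein and
Fisher \cite{FWGF}, consists of insulating lobes of integer density surrounded
by a superfluid. It is computed from a one-site mean-field theory.

Parts of this picture are known rigorously. Bru and Dorlas \cite{BD} solved the
model on the complete graph. Fern\'andez, Fr\"ohlich and Ueltschi \cite{FFU}
treated the Mott phase by expansions at small hopping. Condensation was proved by
reflection positivity for hard-core bosons at half filling \cite{KLS,ALSSY}, a
method which does not apply at finite repulsion. The energy of the dilute lattice
gas is studied in \cite{MNW}. In the continuum, condensation of the dilute
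hard-sphere gas in the thermodynamic limit was recently obtained in the preprint
\cite{OAI}, by moving particles along random routes. That argument relies on
diluteness, whereas the Mott lobes lie at strong coupling and density of order
one.

The work closest to ours is that of Farhat, P\'erice and Petrat \cite{FPP}. By
means of a quantum de Finetti theorem, they prove that the ground state energy per
site converges to the mean-field energy when the coordination number $z$ tends to
infinity. Their compactness argument gives no rate, and they leave the phase
transition aside. For spins of bounded dimension, the general product-state
approximation of Brand\~ao and Harrow \cite{BH} has error $O(z^{-1/3})$.

We determine the rate, and we prove that the convergence persists after
differentiating with respect to a symmetry-breaking field at zero field, with the
thermodynamic limit taken first. The second statement does not follow from the
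first: the energy bounds hold equally on one-dimensional lattices with a long
hopping range, where no condensation is expected. To our knowledge, this is the
first proof of the superfluid--Mott transition for the Bose--Hubbard model with
finite repulsion on a lattice of finite coordination number.

\subsection{Model}

Let $G$ be a finite simple $z$-regular graph with vertex set $V$. Put
$P_{xy}=1/z$ if $x\sim y$ and $P_{xy}=0$ otherwise. Each site carries the space
$\ell^2(\mathbb N_0)$, with the usual operators $a$, $a^*$ and $\cN=a^*a$. We write
$\cN_V=\sum_x\cN_x$, and $a(f)=\sum_xf_xa_x$ for real $f$. Throughout, $U>0$,
$J\ge0$, $\mu\in\mathbb R$ and $\nu:=\mu-J$. The Hamiltonian with field $b$ is
\begin{equation}\label{eq:H}
H(b)=\sum_xh_x-J\sum_{x,y}P_{xy}a_x^*a_y-b\sum_x(a_x+a_x^*),\qquad
h=\frac U2\cN(\cN-1)-\nu\cN .
\end{equation}
The operator studied in \cite{FPP} is $H(0)$. We compare
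$e_G(\mu,b)=|V|^{-1}\inf\operatorname{spec}H(b)$ with
\begin{equation}\label{eq:emf}
e_\mf(\mu,b)=\inf_{\|\varphi\|=1}
\Big(\av{\varphi,(h-b(a+a^*))\varphi}-J|\av{\varphi,a\varphi}|^2\Big).
\end{equation}
Both functions are concave in $(\mu,b)$ and even in $b$. The trial states
$\varphi^{\otimes V}$ give $e_G\le e_\mf$.

If $\nu\notin U\mathbb N_0$, the ground state of $h$ is $|n\rangle$, where $n$ is
the least nonnegative integer with $nU>\nu$. Its susceptibility is
\[
\chi_0=\frac{n+1}{nU-\nu}+\frac{n}{\nu-(n-1)U},
\]
the second term being absent for $n=0$. The \emph{$n$-th mean-field Mott lobe} is
the set of parameters with this value of $n$ and with $J\chi_0<1$. For
$\nu\in U\mathbb N_0$ we set $\chi_0=\infty$. We show in
Proposition~\ref{prop:mf} that, for $J>0$, all minimizers of \eqref{eq:emf} at
$b=0$ have the same value $\alpha_\mf$ of $|\av{\varphi,a\varphi}|$, and that
$\alpha_\mf>0$ exactly when $J\chi_0>1$.

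For $b>0$, the operator $H(b)$ has a unique normalized positive ground state
$\psi$. We denote its expectations by $\av{\cdot}$ and put
\[
m_G(b)=\frac1{|V|}\sum_x\av{a_x}=-\frac12\partial_be_G(\mu,b).
\]
This is a nondecreasing function of $b$, and concavity gives
\begin{equation}\label{eq:mconc}
m_G(b)\le\frac{e_G(\mu,0)-e_G(\mu,2b)}{2b}.
\end{equation}
Given a finite symmetric set $S\subset\Z^d\setminus\{0\}$, let $G_L$ be the torus
$(\Z/L\Z)^d$ with $x\sim y$ when $x-y\in S$ modulo $L$. For large $L$ its degree is
$z=|S|$. The \emph{superfluid order parameter} is the Bogoliubov quasi-average
\[
m_*(S)=\lim_{b\downarrow0}\ \liminf_{L\to\infty}\ m_{G_L}(b).
\]
We consider the following families, which cover the examples of \cite{FPP}:
\begin{itemize}
\item[(A)] $S=\{x:0<|x|_1\le\ell\}$ with $\ell\ge1$ fixed and $d\to\infty$. The
case $\ell=1$ is the nearest-neighbour lattice.
\item[(B)] $S=\{x:0<|x|_2\le r\}$ with $d\ge3$ fixed and $r\to\infty$.
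\end{itemize}
Unless stated otherwise, $c$ and $C$ are positive constants that depend only on
$J,\mu,U$.

\subsection{Main results}

Our first result is the sharp form of the main theorem of \cite{FPP}.

\begin{theorem}[Optimal convergence rate]\label{th:energy}
For every $z\ge1$, every $z$-regular graph $G$ and every $b\ge0$,
\begin{equation}\label{eq:explicit}
e_\mf\Big(\mu+\frac Uz,b\Big)-\frac{J-\mu}{2z}\le e_G(\mu,b)\le e_\mf(\mu,b).
\end{equation}
If $J>0$ and $\mu>0$, then
\begin{equation}\label{eq:rate}
\frac cz\le e_\mf(\mu,0)-e_G(\mu,0)\le\frac Cz .
\end{equation}
\end{theorem}

If $J=0$ or $\mu\le0$, then $H(0)$ has a product ground state and the difference
in \eqref{eq:rate} vanishes. The next two results give the phase diagram.

\begin{theorem}[Mott phase]\label{th:mott}
Let the parameters lie in the $n$-th mean-field Mott lobe. Let $\Delta>0$ be the
distance from $\mu$ to the complement of the lobe at fixed $J,U$, and put
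$\chi=\chi_0/(1-J\chi_0)$. On every regular graph, of any degree:
\begin{itemize}
\item[(i)] $H(0)\ge|V|e_G(\mu,0)+\Delta\,\big|\cN_V-n|V|\big|$;
\item[(ii)] $e_G(\mu,b)\ge e_G(\mu,0)-\chi b^2$ and $m_G(b)\le2\chi b$ for all
$b>0$;
\item[(iii)] every ground state of $H(0)$ satisfies
$|V|^{-1}\sum_{x,y}\av{a_x^*a_y}\le\frac12\sqrt{\chi(2Un-\mu)}$.
\end{itemize}
\end{theorem}

Thus the density is exactly $n$, there is a uniform charge gap, and there is
neither symmetry breaking nor a condensate.

\begin{theorem}[Superfluid phase and order parameter]\label{th:sf}
For all $J>0$, $U>0$ and $\mu\in\mathbb R$, along each of the families
\textup{(A)} and \textup{(B)},
\[
\lim_{z\to\infty}m_*(S)=\alpha_\mf .
\]
In particular, if $J\chi_0>1$, then $m_*(S)>0$ for all sufficiently large finite
$z$.
\end{theorem}

\begin{remark}
By Theorem~\ref{th:LY}(ii) below, $\av{a_x^*a_y}\ge m_{G_L}(b)^2$ for all $x,y$.
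When $m_*>0$, the infinite-volume states obtained by letting $L\to\infty$ and then
$b\downarrow0$ therefore have off-diagonal long-range order. We do not prove
long-range order for the finite-volume ground state at $b=0$. The threshold on $z$
depends on the parameters, so the theorem makes no claim about the
nearest-neighbour lattice $\Z^3$.
\end{remark}

The main structural input is the following. We view $\psi$ as a function of the
occupation numbers $\eta\in\mathbb N_0^V$ and define
\[
v_x(\eta)=\frac{(a_x\psi)(\eta)}{\psi(\eta)}
=\sqrt{\eta_x+1}\,\frac{\psi(\eta+\delta_x)}{\psi(\eta)},\qquad
\sigma^2(f)=\av{a^*(f)a(f)}-\av{a(f)^2}.
\]

\begin{theorem}[Lee--Yang inequalities]\label{th:LY}
Let $b>0$, let $V$ be any finite set, and let $P$ in \eqref{eq:H} be any symmetric
matrix with nonnegative entries. For $f,g:V\to[0,\infty)$ and $\lambda>0$:
\begin{itemize}
\item[(i)] $v_x(\eta+\delta_y)\le v_x(\eta)$ for all $x,y,\eta$;
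\item[(ii)] $\av{a^*(f)a(g)}\ge\av{a(f)}\av{a(g)}$ and
$\av{a(f)^2}\le\av{a(f)}^2$;
\item[(iii)] $\|e^{-\lambda a(f)}\psi\|^2\le
\exp\big(-2\lambda\av{a(f)}+16\lambda^2\sigma^2(f)\big)$.
\end{itemize}
\end{theorem}

These inequalities hold because $\psi$ is a limit of stable polynomials in the
Bargmann representation. The stability-preserving operations that we use are
classical \cite{LS,BB}, and the link with negative dependence is known from
\cite{BBL}. For Lee--Yang properties of quantum spin systems see
\cite{SF,WBGL}, and for generators of stability-preserving semigroups see
\cite{Wei}. Part (iii) is an inequality of Sz\'asz type, compare \cite{Knese}.

Theorem~\ref{th:energy} is proved in Section~\ref{sec:energy},
Theorem~\ref{th:mott} in Section~\ref{sec:mott} and Theorem~\ref{th:sf} in
Section~\ref{sec:sf}. Section~\ref{sec:LY} contains the proof of
Theorem~\ref{th:LY}. From the earlier sections, it uses only the first paragraph
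of Section~\ref{ssec:gs} and Proposition~\ref{prop:product}.

\section{Ground state energy}\label{sec:energy}

\subsection{Ground state representation}\label{ssec:gs}

On the $N$-particle sector we have $H(0)\ge c_GN^2-C_G$, while the field term has
size $O(\sqrt N)$. Hence $H=H(b)$ has compact resolvent and the finite-particle
vectors form a core. Let $E$ be its lowest eigenvalue. For $b>0$, the
off-diagonal matrix elements are nonpositive and connect all configurations. So
$\psi$ is unique, strictly positive and analytic in $b$. The eigenvalue equation
bounds the sector components for large $N$ by
$\|\psi_N\|\le C_{G,b}N^{-3/2}(\|\psi_{N-1}\|+\|\psi_{N+1}\|)$. Thus $\psi$ lies in
the domain of $e^{\lambda\cN_V}$ for every $\lambda$, which justifies the
commutator computations below.

We have
\begin{equation}\label{eq:comm}
[H,a_x]=-(U\cN_x-\nu)a_x+J(Pa)_x+b .
\end{equation}
Taking the expectation of $[a(f),[H,a^*(f)]]$ in a ground state gives, for all
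$b\ge0$,
\begin{equation}\label{eq:double}
\av{a(f)(H-E)a^*(f)}+\av{a^*(f)(H-E)a(f)}
=\sum_xf_x^2\big(2U\av{\cN_x}-\nu\big)-J\av{f,Pf}.
\end{equation}

For $b>0$, let $\PP$ be the probability measure $\psi(\eta)^2$, with expectation
$\E$. The operator $\cL=\psi^{-1}(H-E)\psi$ defines a symmetric Markov semigroup
$e^{-t\cL}$ on $L^2(\PP)$. With $\nabla_yg(\eta)=g(\eta+\delta_y)-g(\eta)$, its
Dirichlet form is
\begin{equation}\label{eq:dirichlet}
\E[g\cL g]=\frac J2\sum_{x,y}P_{xy}\E\big[v_xv_y(\nabla_xg-\nabla_yg)^2\big]
+b\sum_y\E\big[v_y(\nabla_yg)^2\big].
\end{equation}
The definition of $v_y$ gives
\begin{equation}\label{eq:shift}
a_y(g\psi)=v_y\,g(\cdot+\delta_y)\,\psi,\qquad
\E\big[v_y^2\,g(\cdot+\delta_y)\big]=\E[\eta_yg],
\end{equation}
and \eqref{eq:comm} becomes
\begin{equation}\label{eq:v}
(\cL+U\eta_x-\nu)v_x=J(Pv)_x+b .
\end{equation}
We also use $w_x=a_x^*\psi/\psi$. It equals $\eta_x/v_x(\eta-\delta_x)$ if
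$\eta_x\ge1$ and vanishes otherwise. By Theorem~\ref{th:LY}(i), $w_x$ is
nondecreasing in $\eta$ and strictly increasing in $\eta_x$.

\subsection{The mean-field minimizer}

Let $J>0$ and $\omega(s)=\inf\operatorname{spec}(h-s(a+a^*))$. This function is
even and concave, and $\omega(s)\ge-C(1+|s|^{4/3})$. Inserting
\begin{equation}\label{eq:legendre}
-|\alpha|^2=\min_{\beta\in\mathbb C}\big(|\beta|^2-2\re\bar\beta\alpha\big)
\end{equation}
in \eqref{eq:emf}, we find
$e_\mf=\min_\beta(\omega(|b+J\beta|)+J|\beta|^2)$. For $b\ge0$ this gives
\[
e_\mf(\mu,b)=\min_{\alpha\ge0}\Phi_b(\alpha),\qquad
\Phi_b(\alpha):=\omega(b+J\alpha)+J\alpha^2 .
\]

\begin{proposition}[Uniqueness of the order parameter]\label{prop:mf}
The function $\Phi_0$ has a unique minimizer $\alpha_\mf$ on $[0,\infty)$. It is
positive if and only if $J\chi_0>1$. Every minimizer of \eqref{eq:emf} at $b=0$
has $|\av{\varphi,a\varphi}|=\alpha_\mf$.
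\end{proposition}

\begin{proof}
Apply Section~\ref{ssec:gs} to a single site with $P=0$ and field $s>0$. Put
$m(s)=\av a=-\omega'(s)/2$, $\tilde v=v-m$ and $\tilde w=w-m$. Second-order
perturbation theory gives
\[
m'(s)=\E\big[(\tilde w+\tilde v)\cL^{-1}(\tilde w+\tilde v)\big].
\]
From $\cL\eta=s(w-v)$ and $\E[\eta(w-v)]=\av{[a,\cN]}=m$ we get
\[
m(s)/s=\E\big[(\tilde w-\tilde v)\cL^{-1}(\tilde w-\tilde v)\big].
\]
Thus $m'-m/s=4\E[\tilde wu]$ with $u=\cL^{-1}\tilde v$. The function $v$ is
nonincreasing, and it is not constant by \eqref{eq:v}. Testing $\cL u=\tilde v$
against $1_{\eta>j}$ yields
\[
s\,\psi(j)^2v(j)\big(u(j+1)-u(j)\big)=\E[\tilde v\,1_{\eta>j}]<0 .
\]
So $u$ is strictly decreasing while $w$ is strictly increasing, and
$\E[\tilde wu]<0$. Hence $m(s)/s$ is strictly decreasing. By perturbation theory,
degenerate if $\nu\in U\mathbb N_0$, it tends to $\chi_0$ as $s\downarrow0$.

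The first two claims now follow, since $\Phi_0$ is coercive and
$\Phi_0'(\alpha)=2J\alpha(1-Jm(s)/s)$ at $s=J\alpha$. The last claim holds because
the functional in \eqref{eq:emf} is at least $\Phi_0(|\av{\varphi,a\varphi}|)$.
\end{proof}

\subsection{Upper energy bound}

We improve the product state by commuting two-site rotations, as is done for
qubits in \cite{AGMS}.

\begin{proposition}[Gain from correlations]\label{prop:UB}
If $J>0$ and $\mu>0$, then $e_G(\mu,0)\le e_\mf(\mu,0)-c/z$.
\end{proposition}

\begin{proof}
Let $\alpha=\alpha_\mf$, and let $\varphi$ be the ground state of
$h_\mf=h-J\alpha(a+a^*)+J\alpha^2$. Its eigenvalue is $e_\mf$, and
$\av{\varphi,a\varphi}=\alpha$. With $\tilde a=a-\alpha$,
\[
H(0)=\sum_x(h_\mf)_x-J\sum_{x,y}P_{xy}\tilde a_x^*\tilde a_y .
\]
We have $\tilde a\varphi\ne0$. For $\alpha>0$ this is the fact that $v$ is not
constant. For $\alpha=0$, the state $\varphi$ is not the vacuum, because $\mu>0$
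and coherent states of small amplitude have negative energy. Also
$\tilde a^*\varphi\ne0$, and both vectors are orthogonal to $\varphi$. Choose a
unit vector $\xi$ in their span that is orthogonal to neither, with phase such that
\[
\gamma:=\im\big(\av{\xi,\tilde a\varphi}\av{\xi,\tilde a^*\varphi}\big)>0 .
\]
Let $X,Y,Z$ be the Pauli matrices in the basis $(\varphi,\xi)$. The compressions of
$h_\mf$ and $\tilde a$ to this plane have the form $e_\mf+c_0(1-Z)$ and
$c_1X+c_2Y+c_3(1-Z)$, where $2\re(\bar c_1c_2)=\gamma$.

Consider the state $\exp(i\theta\sum X_xX_y)\varphi^{\otimes V}$, with the sum
running over the edges. Put $T_x=\sum_{y\sim x}X_y$. Conjugation by this unitary
fixes $X_x$, and multiplies $Y_x$ and $Z_x$ on the right by $e^{2i\theta X_xT_x}$.
In $\varphi^{\otimes V}$ the $X_x$ are independent symmetric signs. For $x\sim y$,
the expectations in the trial state are therefore
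\[
\av{Z_x}=\cos^z2\theta,\qquad\av{X_xX_y}=0,\qquad
\av{X_xY_y}=\sin2\theta\,\cos^{z-1}2\theta .
\]
Likewise, $\av{Y_xY_y}$ is the mean of
$\sin(2\theta(T_x-X_y))\sin(2\theta(T_y-X_x))$ over these signs, so its modulus is
at most $4z\theta^2$. Moreover
$0\le\av{(1-Z_x)(1-Z_y)}\le2\av{1-Z_x}\le4z\theta^2$. The remaining terms are odd
under $\prod_xZ_x$ and vanish. The energy per site is thus at most
\[
e_\mf-J\gamma\sin2\theta\,\cos^{z-1}2\theta+Cz\theta^2 .
\]
Take $\theta$ to be a small constant times $1/z$.
\end{proof}

\subsection{Lower energy bound}

We apply the $c$-number substitution, in the form of \cite{LSY}, to the averaged
mode of the neighbours of each site.

\begin{proof}[Proof of Theorem~\ref{th:energy}]
Write $h^b=h-b(a+a^*)$ and $e=e_\mf(\mu,b)$. By \eqref{eq:legendre},
\begin{equation}\label{eq:onesite}
h^b-J(\bar\beta a+\beta a^*)+J|\beta|^2\ge e\qquad(\beta\in\mathbb C).
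\end{equation}
Fix $x$ and put $B=(Pa)_x$, so that $[B,B^*]=1/z$. Let $\Pi_\beta$ be the orthogonal
projection onto $\ker(B-\beta)$. It is a coherent state projection in the mode
$\sqrt zB$, and the identity in all orthogonal modes. With $d\beta$ equal to
$z/\pi$ times Lebesgue measure, we have, as forms on finite-particle vectors,
\begin{equation}\label{eq:antiwick}
\int\beta^j\bar\beta^k\,\Pi_\beta\,d\beta=B^j(B^*)^k .
\end{equation}
The projection $\Pi_\beta$ commutes with operators at $x$. Multiplying
\eqref{eq:onesite} at $x$ by $\Pi_\beta$ and integrating gives
\begin{equation}\label{eq:core}
h_x^b-J(B^*a_x+a_x^*B)+JBB^*\ge e .
\end{equation}
Next let $\bar h=z^{-1}\sum_{y\sim x}h_y^b$. Averaging \eqref{eq:onesite} over the
neighbours gives $\Pi_\beta\bar h\Pi_\beta\ge(e+J|\beta|^2)\Pi_\beta$. For $y\sim x$,
the operator $a_y-B$ commutes with $B$ and $B^*$. By \eqref{eq:antiwick}, the map
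$O\mapsto\int\Pi_\beta O\Pi_\beta\,d\beta$ therefore fixes $a_y$ and $a_y^*$, and sends
\[
\cN_y\mapsto\cN_y+\frac1z,\qquad
(a_y^*)^2a_y^2\mapsto(a_y^*)^2a_y^2+\frac4z\cN_y+\frac2{z^2}.
\]
Consequently
\begin{equation}\label{eq:shell}
\bar h+\frac{2U}{z^2}\sum_{y\sim x}\cN_y+\frac{J-\mu}z+\frac U{z^2}\ge e+JBB^* .
\end{equation}
When we add \eqref{eq:core} and \eqref{eq:shell}, the terms $JBB^*$ cancel. Summing
over $x$ yields
\[
H(b)+\frac Uz\cN_V\ge|V|\Big(e_\mf(\mu,b)-\frac{J-\mu}{2z}-\frac U{2z^2}\Big).
\]
Replacing $\mu$ by $\mu+U/z$ proves \eqref{eq:explicit}. Since $e_\mf$ is finite and
concave, it is locally Lipschitz. Hence
\begin{equation}\label{eq:Cz}
e_\mf(\mu,b)-e_G(\mu,b)\le C/z\qquad(0\le b\le1).
\end{equation}
Together with Proposition~\ref{prop:UB}, this proves \eqref{eq:rate}.
\end{proof}

\section{The Mott phase}\label{sec:mott}

\subsection{A Gaussian inequality}

For $t\ge0$ let $H_t=\sum_xh_x-t\sum_{x,y}P_{xy}a_x^*a_y$, with $\nu$ fixed, so that
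$H_J=H(0)$. We call an operator \emph{elementary} if it is $1+\varepsilon\cN_x$ with
$\varepsilon>0$, or the second quantization $\Gamma(Q)$ of an invertible matrix $Q$
with nonnegative entries.

\begin{proposition}[Product formula]\label{prop:product}
For $\tau,t\ge0$ and $\nu\in\mathbb R$, the restriction of $e^{-\tau H_t}$ to
$\{\cN_V\le N\}$ is a limit of products of elementary operators.
\end{proposition}

\begin{proof}
The space is finite-dimensional, so the Lie product formula applies. The
exponential of the hopping term is $\Gamma(e^{\tau tP})$, and $e^{s\cN_x}$ is
elementary for real $s$. Finally, with $\varepsilon=\sqrt{\tau U/k}$,
\[
\big[(1+\varepsilon\cN_x)e^{-\varepsilon\cN_x}\big]^k\longrightarrow
e^{-\tau U\cN_x^2/2}\qquad(k\to\infty).\qedhere
\]
\end{proof}

Fix $T>0$. Let $\Omega_n=|n\rangle^{\otimes V}$ and
$Z_T=\av{\Omega_n,e^{-TH_t}\Omega_n}$. For $u_i,u_j'\in V\times[0,T]$, define
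$\cG(u_1,\dots,u_k;u_1',\dots,u_k')$ as follows. In this matrix element, insert an
annihilation operator at the site and imaginary time of each $u_i$, and a creation
operator at those of each $u_j'$, with later times to the left. Then divide by
$Z_T$. Operators at equal times are kept in a fixed order. These functions are
nonnegative.

\begin{proposition}[Gaussian inequality]\label{prop:gauss}
With a hat denoting omission,
\[
\cG(u_1,\dots,u_k;u_1',\dots,u_k')\le\sum_{j=1}^k\cG(u_1;u_j')\,
\cG(u_2,\dots,u_k;u_1',\dots,\widehat{u_j'},\dots,u_k').
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:product}, we may replace the propagators between
consecutive insertions by products of elementary operators, the same in all
correlation functions that occur. Write $\Omega_n$ as a multiple of
$\prod_x(a_x^*)^n\Omega_0$, and write
$1+\varepsilon\cN_x=\varepsilon(a_x^*a_x+\varepsilon^{-1})$. Move all creation
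operators to the left, using $\Gamma(Q)a^*(f)=a^*(Qf)\Gamma(Q)$.

Up to a common constant, each matrix element becomes a sum over the perfect
matchings of a bipartite graph with nonnegative edge weights. Its vertices are the
annihilation and creation operators. If $a_x$ stands to the left of $a_y^*$, the
pair has as weight the $(x,y)$ entry of the product of the matrices $Q$ between
them. The two operators of one factor $a_x^*a_x+\varepsilon^{-1}$ are joined with
weight $\varepsilon^{-1}$. All other weights vanish. Omitting an insertion deletes
its vertex and changes no other weight.

We now use the path-switching argument for dimers \cite{HL}. Superpose a matching
with all $2k$ insertions and a matching with none. The insertions have degree one
and all other vertices have degree two. The alternating path from $u_1$ begins and
ends with an edge of the first matching. It has odd length, so it ends at some
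$u_j'$. Exchange the two matchings along this path. This produces a matching whose
insertions are $u_1,u_j'$, and a matching with the remaining insertions. The map
preserves the product of the weights. It is injective, because the superposition
and hence the path are unchanged. Summing and dividing by $Z_T^2$ proves the claim.
\end{proof}

\subsection{The susceptibility bound}

The differential inequality below is the one familiar from the Ising model
\cite{Aiz}.

\begin{proof}[Proof of Theorem~\ref{th:mott}]
Write $\int du=\sum_x\int_0^Td\tau$ and $\chi_T(t)=\sup_u\int\cG(u;u')\,du'$. At
$t=0$,
\[
\cG\big((x,\tau);(y,\tau')\big)=\delta_{xy}
\begin{cases}(n+1)e^{-(\tau-\tau')(nU-\nu)},&\tau>\tau',\\
n\,e^{-(\tau'-\tau)(\nu-(n-1)U)},&\tau<\tau'.\end{cases}
\]
Hence $\chi_T(0)\le\chi_0$. Duhamel's formula and Proposition~\ref{prop:gauss} give
\begin{align*}
\partial_t\cG(u;u')&=\sum_{x,y}P_{xy}\int_0^T
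\Big[\cG\big(u,(y,\tau);u',(x,\tau)\big)
-\cG(u;u')\,\cG\big((y,\tau);(x,\tau)\big)\Big]d\tau\\
&\le\sum_{x,y}P_{xy}\int_0^T\cG\big(u;(x,\tau)\big)\,\cG\big((y,\tau);u'\big)\,d\tau .
\end{align*}
The function $\chi_T$ is bounded on $[0,J]$, and we obtain
$\chi_T(t)\le\chi_0+\int_0^t\chi_T(s)^2ds$. It follows that $\chi_T(J)\le\chi$ for
every $T$.

Now set $t=J$. The Dyson series in $b$ has nonnegative terms, and it is justified
by truncating the particle number and monotone convergence. Iterating
Proposition~\ref{prop:gauss}, we find
\[
\av{\Omega_n,e^{-TH(b)}\Omega_n}
=Z_T\sum_{k\ge0}\frac{b^{2k}}{(k!)^2}
\int\cG(u_1,\dots,u_k;u_1',\dots,u_k')\,du\,du'
\le Z_T\,e^{b^2\chi|V|T}.
\]
Let $E_N(\mu)$ be the lowest energy of $H(0)$ in the $N$-particle sector. We have
$\av{\Omega_n,\psi}>0$ and $Z_T\le e^{-TE_{n|V|}}$. Letting $T\to\infty$ gives
\[
|V|e_G(\mu,b)\ge E_{n|V|}(\mu)-\chi b^2|V| .
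\]
With \eqref{eq:mconc}, this proves (ii). Letting $b\to0$ shows that $N=n|V|$
minimizes $E_N(\mu)$. The same holds at every $\mu'$ with $|\mu'-\mu|<\Delta$. Since
$E_N(\mu')=E_N(\mu)-(\mu'-\mu)N$, we obtain (i).

For (iii), let $\phi$ be a ground state of $H(0)$. By (i) it has $n|V|$ particles.
Put $A=\sum_x(a_x+a_x^*)$. In the state $\phi$, using \eqref{eq:double} with $f=1$,
\[
\av A=0,\qquad\av{A^2}=|V|+2\sum_{x,y}\av{a_x^*a_y},\qquad
\av{A(H(0)-E)A}=(2Un-\mu)|V| .
\]
Use $\phi+\lambda bA\phi$ as a trial state in (ii). The terms of order $b^2$ give
\[
\lambda^2(2Un-\mu)|V|-2\lambda\av{A^2}+\chi|V|\ge0\qquad(\lambda\in\mathbb R).
\]
Hence $\av{A^2}\le|V|\sqrt{\chi(2Un-\mu)}$.
\end{proof}

\section{The superfluid phase}\label{sec:sf}

In this section $J>0$, $0<b\le1$ and $G=G_L$. The ground state is translation
invariant, and we write
\[
m=\av{a_0},\qquad M(b)=\E[v_0^{-2}].
\]
We first show that a bound on $M$ makes the fluctuations $\sigma^2(f)$ small when
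$f$ is spread out. We then show that small fluctuations imply a bound on $M$. A
continuity argument in $b$, of the kind used with the lace expansion \cite{Slade},
combines the two estimates.

\subsection{The geometric input}

\begin{definition}[Spreading]\label{def:spread}
Let $R\ge1$ and $\delta>0$, and let $P$ be the transition operator on $\Z^d$ of the
walk with uniform steps in $S$. We call $S$ \emph{$(R,\delta)$-spreading} if there
are probability vectors $f_k$, $k\ge1$, with $f_1=P\delta_0$ and
\[
f_k\le R^kP^k\delta_0,\qquad
\|f_k\|_2^2\,\av{f_k,(1-P)^{-1}f_k}\le\delta k^{-4}.
\]
\end{definition}

\begin{proposition}\label{prop:spread}
Along each family \textup{(A)} or \textup{(B)}, the set $S$ is
$(R,\delta)$-spreading for large $z$, with $R$ fixed and $\delta\to0$.
\end{proposition}

\begin{proof}
Here constants depend on $\ell$ in case (A) and on $d$ in case (B).

(A) Take $R=1$ and $f_k=P^k\delta_0$. Put $p_k=\|f_k\|_2^2=P^{2k}(0,0)\le1/z$. For
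$d\ge6\ell$, split the coordinates into six groups of size at least
$\lfloor d/6\rfloor$. Summing the coordinates within each group maps the walk to a
symmetric walk on $\Z^6$. Its step distribution $q$ gives mass at least
$\binom{\lfloor d/6\rfloor}{\ell}(2d+1)^{-\ell}\ge c$ to each of the points
$\pm\ell e_j$. Thus $\hat q(\xi)^2\le1-c\sum_j(1-\cos2\ell\xi_j)$. Integrating
$\hat q^{2k}$ gives $p_k\le Ck^{-3}$, uniformly in $d$. It follows that
$p_k\le Cz^{-1/3}k^{-2}$. Since $(1-P)^{-1}\le2(1-P^2)^{-1}$, we also have
\[
\av{f_k,(1-P)^{-1}f_k}\le2\sum_{j\ge k}p_j\le Ck^{-2}.
\]
So we may take $\delta=Cz^{-1/3}$.

(B) For $k\ge2$, let $f_k$ be uniform on $\{|x|_2\le kr/4\}$. For $x$ in this ball,
consider the paths from $0$ to $x$ whose $j$-th point lies within distance $r/4$ of
$jx/k$ for $0<j<k$, with consecutive points distinct. All their steps belong to $S$,
and there are at least $(cz)^{k-1}$ of them. Hence $P^k(0,x)\ge c^{k-1}/z$. As
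$f_k\le C/z$, the first condition holds with $R$ independent of $r$.

The set $S\cup\{0\}$ contains a cube of side comparable to $r$. Keeping only this
cube in the sum $1-\hat P(\xi)=z^{-1}\sum_{x\in S}(1-\cos\xi\cdot x)$ gives
$1-\hat P(\xi)\ge c\min(1,r^2|\xi|^2)$ on $[-\pi,\pi]^d$. For all $k\ge1$ we have
$\|f_k\|_2^2\le C(kr)^{-d}$ and $|\hat f_k|\le1$. Therefore
\[
\av{f_k,(1-P)^{-1}f_k}\le C\int_{|\xi|\le1/(kr)}\frac{d\xi}{r^2|\xi|^2}
+Ck^2\|f_k\|_2^2\le Cr^{-d}k^{2-d}.
\]
Since $2-2d\le-4$, we may take $\delta=Cr^{-2d}$.
\end{proof}

\subsection{An infrared bound}

\begin{proposition}[Local particle number]\label{prop:number}
We have $\av{\cN_x^2}\le C$, and $H-E-\lambda\cN_x\ge-C\lambda(1+\lambda)$ for all
$\lambda\ge0$.
\end{proposition}

\begin{proof}
Let $\phi$ be the ground state of $H'=H-\lambda\cN_x$, and let
$\rho=\max_y\av{\phi,\cN_y\phi}$. The inequality $\av{a_y\phi,[H',a_y]\phi}\ge0$,
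together with \eqref{eq:comm} and Cauchy--Schwarz, gives for every $y$
\[
U\av{\phi,\cN_y(\cN_y-1)\phi}\le(|\nu|+\lambda+J)\rho+\sqrt\rho .
\]
At a maximizing site the left side is at least $U(\rho^2-\rho)$, so
$\rho\le C(1+\lambda)$. Taking $\lambda=0$ gives the first claim. The second follows
from $\inf\operatorname{spec}H'\ge E-\lambda\rho$.
\end{proof}

\begin{proposition}[Infrared bound]\label{prop:IR}
For every probability vector $f$ on $V$,
\[
\sigma^2(f)\le C\Big((1+M)\,\|f\|_2^2\,\av{f,(J(1-P)+b)^{-1}f}\Big)^{1/4}.
\]
\end{proposition}

\begin{proof}
Let $g=\sum_xf_xw_x=a^*(f)\psi/\psi$. Then $g\ge0$ and $\nabla_yg\ge0$ for all $y$.
By \eqref{eq:double} and Proposition~\ref{prop:number},
$\E[g\cL g]\le C\|f\|_2^2$. Put $u_y=\E[\nabla_yg]$. Cauchy--Schwarz gives
\begin{align*}
(u_x-u_y)^2&\le\E[(v_xv_y)^{-1}]\ \E\big[v_xv_y(\nabla_xg-\nabla_yg)^2\big],\\
u_y^2&\le\E[v_y^{-1}]\ \E\big[v_y(\nabla_yg)^2\big].
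\end{align*}
In both lines the first factor is at most $1+M$. By \eqref{eq:dirichlet},
\[
\av{u,(J(1-P)+b)u}\le C(1+M)\|f\|_2^2,
\]
and hence
\begin{equation}\label{eq:fu}
\av{f,u}^2\le C(1+M)\|f\|_2^2\,\av{f,(J(1-P)+b)^{-1}f}.
\end{equation}
On the other hand, the two identities \eqref{eq:shift} yield
\begin{align*}
\sum_yf_y\E[v_y\nabla_yg]&=\av{a(f)a^*(f)}-\av{a(f)^2}=\|f\|_2^2+\sigma^2(f),\\
\sum_yf_y\E[v_y^2\nabla_yg]&\le\sum_yf_y\E[\eta_yg]
=\sum_yf_y\av{\cN_y\psi,a^*(f)\psi}\le C .
\end{align*}
Cauchy--Schwarz with the nonnegative weights $f_y\nabla_yg$ now gives
$\sigma^2(f)\le C\av{f,u}^{1/2}$. We conclude by \eqref{eq:fu}.
\end{proof}

\subsection{Negative moments}

We first iterate \eqref{eq:v}. Let $\eta(t)$ be the Markov process with semigroup
$e^{-t\cL}$. Let $x_0=0,x_1,\dots$ be the random walk with transition matrix $P$.
Let $0=T_0<T_1<\dots$ have independent increments, uniform on $[0,1]$. These three
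objects are taken independent. We write $\mathbf E_\eta$ for the expectation with
$\eta(0)=\eta$, and $\mathbf E,\mathbf P$ for the stationary law. Put
\[
A_k=\sum_{j=0}^{k-1}\int_{T_j}^{T_{j+1}}\eta_{x_j}(t)\,dt .
\]
By Proposition~\ref{prop:number},
$\|e^{-\tau(\cL-\lambda\eta_x)}\|\le e^{C\lambda(1+\lambda)}$ for $0\le\tau\le1$.
Conditioning on the walk and the times, the Feynman--Kac formula gives
\begin{equation}\label{eq:expA}
\mathbf E\,e^{\lambda A_k}\le e^{C\lambda(1+\lambda)k}\qquad(\lambda\ge0).
\end{equation}
Duhamel's formula for \eqref{eq:v}, with the positive boundary term dropped, gives
\begin{equation}\label{eq:duhamel}
v_x\ge e^{-|\nu|}\int_0^1e^{-\tau(\cL+U\eta_x)}\big(J(Pv)_x+b\big)\,d\tau .
\end{equation}
Keeping only the term $b$, we get $v_0\ge be^{-|\nu|}\mathbf E_\eta e^{-UA_1}$. By
Jensen's inequality and \eqref{eq:expA},
\begin{equation}\label{eq:apriori}
\E[v_0^{-4}]\le Cb^{-4}.
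\end{equation}
Keeping only the hopping term in \eqref{eq:duhamel} and iterating $k$ times, we get
\begin{equation}\label{eq:FK}
v_0(\eta)\ge\big(Je^{-|\nu|}\big)^k\,
\mathbf E_\eta\big[e^{-UA_k}v_{x_k}(\eta(T_k))\big].
\end{equation}

\begin{proposition}[Small fluctuations bound $M$]\label{prop:neg}
Let $J\chi_0>1$ and $R\ge1$. There are $\sigma_0,M_0>0$, depending only on
$J,\mu,U,R$, with the following property. For every $b_1\in(0,1]$ there is an
integer $K\ge1$, independent of $S$ and $L$, such that $M(b)\le M_0$ whenever
$b\in[b_1,1]$ and there are probability vectors $f_1=P\delta_0,f_2,\dots,f_K$ on $V$
with
\[
f_k\le R^kP^k\delta_0,\qquad\sigma^2(f_k)\le\sigma_0^2/k .
\]
\end{proposition}

\begin{proof}
Note that $\sigma_0$ and $M_0$ must not depend on $b_1$.

\step{A lower bound on $m$}
By Theorem~\ref{th:LY}(ii), $\|(a(f_1)-m)\psi\|^2\le\sigma^2(f_1)$. Therefore
$\av{a_0^*(Pa)_0}\le m^2+C\sigma(f_1)$. Moreover
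\[
\av{h_0}-2bm-Jm^2=\av{h_0-(b+Jm)(a_0+a_0^*)}+Jm^2\ge\Phi_b(m).
\]
Since $e_G=\av{h_0}-2bm-J\av{a_0^*(Pa)_0}$ and $e_G\le e_\mf$, we obtain
\begin{equation}\label{eq:almostmin}
\Phi_b(m)\le\min\Phi_b+C\sigma(f_1).
\end{equation}
For no $b\in[0,1]$ is $\alpha=0$ a minimizer of $\Phi_b$. For $b=0$ this is
Proposition~\ref{prop:mf}, and for $b>0$ we have $\Phi_b'(0)=J\omega'(b)<0$. By
compactness there is $m_1>0$ such that $\Phi_b(\alpha)\ge\min\Phi_b+c$ for all
$\alpha\in[0,m_1]$ and $b\in[0,1]$. If $\sigma_0$ is small, \eqref{eq:almostmin}
forces $m\ge m_1$.

\step{Lower tails of averages}
Let $f$ be a probability vector and $v(f)=\sum_xf_xv_x$. By \eqref{eq:shift} and
Theorem~\ref{th:LY}(i), $0\le a(f)^j\psi\le v(f)^j\psi$ pointwise for every $j$.
Let $\varepsilon>0$ and $\lambda=1/(2\varepsilon)$. On the event
$\{v(f)\le\varepsilon\}$, the exponential series gives
$e^{-\lambda a(f)}\psi\ge(2-e^{1/2})\psi\ge\psi/3$. By Theorem~\ref{th:LY}(iii),
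\begin{equation}\label{eq:tail}
\PP\big(v(f)\le\varepsilon\big)\le
9\exp\Big(-\frac{m_1}\varepsilon+\frac{4\sigma^2(f)}{\varepsilon^2}\Big).
\end{equation}

\step{From averages to one site}
Fix $k\le K$, and let $W=f_k(x_k)/P^k(0,x_k)\le R^k$. Put
$c_1=\min(1,Je^{-|\nu|})/R$. Inserting $W/R^k\le1$ in \eqref{eq:FK}, we obtain for
any $\Lambda>0$
\begin{equation}\label{eq:I12}
v_0\ge c_1^ke^{-U\Lambda k}(I_1-I_2),
\end{equation}
where
\[
I_1(\eta)=\mathbf E_\eta\big[v(f_k)(\eta(T_k))\big],\qquad
I_2(\eta)=\mathbf E_\eta\big[W\,v_{x_k}(\eta(T_k))\,1_{A_k>\Lambda k}\big].
\]
We bound $\E I_2$ by Cauchy--Schwarz, using stationarity,
$\E v_0^2=\av{\cN_0}\le C$, and \eqref{eq:expA} with $\lambda=8U$. This gives
\[
\E I_2\le CR^k\,\mathbf P(A_k>\Lambda k)^{1/2}\le CR^ke^{(C-4U\Lambda)k}.
\]
Set $\theta=U\Lambda+1-\log c_1$. We fix $\Lambda$, depending only on $J,\mu,U,R$,
so large that the last bound is at most $e^{-3\theta k}/k$ for all $k\ge1$.

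Next put $D=(3\theta+1)/m_1$, require $\sigma_0\le1/(2D)$, and take
$\varepsilon=1/(Dk)$. Then \eqref{eq:tail} gives
$\PP(v(f_k)\le\varepsilon)\le9e^{-3\theta k}$. If $I_1(\eta)\le\varepsilon/2$, the
process started from $\eta$ satisfies $v(f_k)(\eta(T_k))\le\varepsilon$ with
probability at least $1/2$. By stationarity and Markov's inequality,
\[
\PP(I_1\le\varepsilon/2)\le18e^{-3\theta k},\qquad
\PP(I_2\ge\varepsilon/4)\le4De^{-3\theta k}.
\]
Outside these two events, \eqref{eq:I12} and $1/k\ge e^{-k}$ give
$v_0\ge t_k:=e^{-\theta k}/(4D)$. Thus
\[
\PP(v_0<t_k)\le(18+4D)e^{-3\theta k}\qquad(1\le k\le K).
\]

\step{Conclusion}
Splitting according to the size of $v_0$,
\[
M\le t_1^{-2}+\sum_{k=1}^{K-1}t_{k+1}^{-2}\,\PP(v_0<t_k)+t_K^2\,\E[v_0^{-4}].
\]
The sum is bounded by a convergent geometric series, independently of $K$. By
\eqref{eq:apriori}, we can choose $K$ in terms of $b_1$ so that the last term is at
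most $1$.
\end{proof}

\subsection{Convergence of the order parameter}

\begin{proof}[Proof of Theorem~\ref{th:sf}]
We distinguish two cases.

\step{The case $J\chi_0>1$}
Let $S$ be $(R,\delta)$-spreading, and take $\sigma_0,M_0$ from
Proposition~\ref{prop:neg}. By \eqref{eq:apriori}, we may enlarge $M_0$ so that
$M(1)\le M_0$ for all $S$ and $L$.

Fix $b_1\in(0,1]$ and the corresponding $K$. The vectors $f_1,\dots,f_K$ of
Definition~\ref{def:spread} have finite support, so for large $L$ they can be
viewed on the torus. In Fourier space, $\av{f_k,(J(1-P)+b_1)^{-1}f_k}$ is a Riemann
sum of a continuous function. Its limit as $L\to\infty$ is at most
$J^{-1}\av{f_k,(1-P)^{-1}f_k}_{\Z^d}$. Hence, for $L$ large depending on $S$ and
$b_1$, Proposition~\ref{prop:IR} gives
\begin{equation}\label{eq:boot}
\sigma^2(f_k)\le\frac Ck\big((1+M(b))\delta\big)^{1/4}
\qquad(k\le K,\ b_1\le b\le1).
\end{equation}
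Assume that $\delta$ is so small that $C((1+2M_0)\delta)^{1/4}\le\sigma_0^2$. This
condition does not involve $b_1$ or $L$. By Proposition~\ref{prop:neg},
\[
M(b)\le2M_0\quad\Longrightarrow\quad M(b)\le M_0\qquad(b_1\le b\le1).
\]

The function $M$ is continuous on $[b_1,1]$. Indeed, the contribution of the
configurations with at most $N$ particles is continuous. By Cauchy--Schwarz,
\eqref{eq:apriori} and Markov's inequality, the remainder is at most
$Cb_1^{-2}(|V|/N)^{1/2}$. Since $M(1)\le M_0$, we conclude that $M(b_1)\le M_0$.

Now \eqref{eq:boot} and \eqref{eq:almostmin} give
\[
\Phi_{b_1}\big(m_{G_L}(b_1)\big)\le\min\Phi_{b_1}+C\big((1+M_0)\delta\big)^{1/8}.
\]
Letting $L\to\infty$ and then $b_1\downarrow0$, we obtain
\[
\Phi_0\big(m_*(S)\big)\le\min\Phi_0+C\big((1+M_0)\delta\big)^{1/8}.
\]
By Proposition~\ref{prop:spread}, $\delta\to0$ along the family while $M_0$ stays
fixed. Proposition~\ref{prop:mf} then gives $m_*(S)\to\alpha_\mf$.

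\step{The case $J\chi_0\le1$}
Here $\alpha_\mf=0$, so any minimizers $\alpha_b$ of $\Phi_b$ tend to $0$ as
$b\downarrow0$. Therefore
\[
e_\mf(\mu,0)\le\Phi_0(\alpha_b+b/J)=e_\mf(\mu,b)+2b\alpha_b+b^2/J
=e_\mf(\mu,b)+o(b).
\]
By monotonicity of $m_G$, \eqref{eq:mconc} and \eqref{eq:Cz}, we have for
$0<b\le1/2$
\[
m_*(S)\le\frac{e_\mf(\mu,0)-e_\mf(\mu,2b)+C/z}{2b}.
\]
Letting $z\to\infty$ and then $b\downarrow0$ gives $m_*(S)\to0$.
\end{proof}

\section{Lee--Yang inequalities}\label{sec:LY}

\subsection{Stability of the ground state}

Let $\HH$ be the open upper half-plane. A polynomial in $p$ variables is
\emph{stable} if it has no zero in $\HH^p$. Let $\mathcal S$ be the class of locally
uniform limits of stable polynomials; it contains $0$. We use three standard facts.
\begin{itemize}
\item[(S1)] The class $\mathcal S$ is closed under partial derivatives. A nonzero
$F\in\mathcal S$ has no zero in $\HH^p$ and satisfies $\im(\partial_jF/F)\le0$ there.
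This follows from factorization in one variable and Hurwitz's theorem.
\item[(S2)] If $F\in\mathcal S$ has real coefficients and $F(0)>0$, then
$\partial_j\partial_k\log F(0)\le0$ for all $j,k$. To see this, extend (S1) by
continuity to the point $iye_k$, divide by $y$, and let $y\downarrow0$.
\item[(S3)] (Lieb--Sokal lemma \cite[Proposition~2.2]{LS}, rotated to $\HH$.) If the
polynomial $\sum_\kappa u^\kappa F_\kappa(\zeta,s)$ is stable in
$(u,\zeta,s)\in\mathbb C^p\times\mathbb C^p\times\mathbb C$, then
$\sum_\kappa(-\partial_\zeta)^\kappa F_\kappa(\zeta,s)$ is stable or zero.
\end{itemize}

We identify a vector $\phi$ with its Bargmann function
$\sum_\eta\phi(\eta)\zeta^\eta/\sqrt{\eta!}$, so that $a_x^*=\zeta_x$ and
$a_x=\partial_x$. Norm convergence implies locally uniform convergence. Let
$\mathcal C\subset\mathcal S$ be the norm closure of the stable polynomials.

\begin{proposition}[Stability]\label{prop:stable}
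For $b>0$, the ground state $\psi$ belongs to $\mathcal C$.
\end{proposition}

\begin{proof}
Elementary operators preserve stable polynomials. Indeed, $\Gamma(Q)$ is the
substitution $\zeta\mapsto Q^{\mathsf T}\zeta$, which maps $\HH^V$ into itself. Also
\[
(1+\varepsilon\cN_x)F=\varepsilon\zeta_xF\cdot
\Big(\frac1{\varepsilon\zeta_x}+\frac{\partial_xF}F\Big),
\]
and the last factor has negative imaginary part on $\HH^V$. By
Proposition~\ref{prop:product}, the bounded operator $e^{-\tau(H(0)-\cN_V)}$
preserves $\mathcal C$.

Let $H'=\sum_x(a_x^*-b)(a_x-b)$ and $s=b(1-e^{-\tau})$. Then
\[
(e^{-\tau H'}F)(\zeta)=e^{-bs|V|}\,e^{s\sum_x\zeta_x}\,F(e^{-\tau}\zeta+s\mathbf 1).
\]
If $F$ is a stable polynomial, this function lies in $\mathcal C$. To see it, replace
$e^{s\sum_x\zeta_x}$ by the stable polynomial $(1+s\sum_x\zeta_x/k)^k$, and use
dominated convergence in the Gaussian integral that gives the Bargmann norm. So
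$e^{-\tau H'}$ preserves $\mathcal C$ too.

Since $H(b)=(H(0)-\cN_V)+H'-b^2|V|$, Trotter's formula shows that $e^{-\tau H(b)}$
preserves $\mathcal C$. The vacuum $\Omega_0=1$ is stable, and
$e^{-\tau(H(b)-E)}\Omega_0$ converges to a positive multiple of $\psi$ as
$\tau\to\infty$.
\end{proof}

\subsection{The correlation inequalities}

\begin{proof}[Proof of Theorem~\ref{th:LY}]
Let $\Psi$ be the Bargmann function of $\psi$.

\step{Part (i)}
The function $F=\partial^\eta\Psi$ lies in $\mathcal S$ and has positive
coefficients. We have $v_x(\eta)=\partial_xF(0)/F(0)$ and
$v_x(\eta+\delta_y)=\partial_x\partial_yF(0)/\partial_yF(0)$. So (i) follows from
(S2).

\step{Part (ii)}
We claim that the entire function
\[
F(s,t)=\av{e^{-\bar sa(f)}\psi,\,e^{ta(g)}\psi}
\]
belongs to $\mathcal S$. By continuity we may assume that $g$ is strictly positive.
First replace $\psi$ by a stable polynomial $q$, and let $\bar q$ be the polynomial
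with conjugated coefficients. The scalar product equals
$\bar q(\partial_\zeta-sf)q(\zeta)$ evaluated at $\zeta=tg$. The polynomial
$\bar q(-u-sf)q(\zeta)$ is stable in $(u,\zeta,s)$, so (S3) proves the claim for $q$.

Now let $q_j\to\psi$ in norm, with $q_j$ stable. For $\varepsilon>0$ the polynomials
$e^{-\varepsilon\cN_V}q_j$ are stable. The operators $e^{ta(g)}e^{-\varepsilon\cN_V}$
are bounded, locally uniformly in $t$, and likewise with $f$. So the claim holds for
$e^{-\varepsilon\cN_V}\psi$. Since $\psi$ is in the domain of $e^{\cN_V}$, we can let
$\varepsilon\to0$, which proves the claim.

The function $F$ has real coefficients and $F(0,0)=1$. Applying (S2) to
$\partial_s\partial_t$ and to $\partial_s^2$ gives (ii).

\step{Part (iii)}
Take $g=f$, and write $m=\av{a(f)}$ and $\sigma^2=\sigma^2(f)$. We must bound
$F(\lambda,-\lambda)$. The functions $g_1=-\partial_sF/F$ and $g_2=-\partial_tF/F$
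have nonnegative imaginary part on $\HH^2$. Put $\gamma_j(u)=g_j(u,u)$. Expanding $F$
to second order gives
\[
\gamma_1(0)=m,\qquad\gamma_2(0)=-m,\qquad\gamma_1'(0)=\gamma_2'(0)=\sigma^2 .
\]
Each $\gamma_j$ is a Pick function that is analytic near $0$ and real on a real
neighbourhood of $0$. It therefore has a Nevanlinna representation
\[
\gamma_j(u)-\gamma_j(0)=u\Big(c_j+\int_{\mathbb R}\frac{d\rho_j(r)}{r(r-u)}\Big),
\]
with $c_j\ge0$ and a positive measure $\rho_j$ that vanishes near $0$. As
$|r-iy|\ge|r|$, this gives
\begin{equation}\label{eq:pick}
|\gamma_j(iy)-\gamma_j(0)|\le y\sigma^2\qquad(y>0).
\end{equation}
Since $\partial_y\log|F(iy,iy)|=\im(\gamma_1+\gamma_2)(iy)\le2y\sigma^2$, we get
\begin{equation}\label{eq:vertical}
\log|F(2i\lambda,2i\lambda)|\le4\lambda^2\sigma^2 .
\end{equation}

Next, the function $r\mapsto g_j(2i\lambda+r,2i\lambda-r)$ is holomorphic with
nonnegative imaginary part on the disc $|r|<2\lambda$. By the Schwarz lemma, for
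$|r|\le\lambda$ it differs from its value at $r=0$ by at most
$2\im\gamma_j(2i\lambda)$. With \eqref{eq:pick}, it therefore differs from
$\gamma_j(0)$ by at most $6\lambda\sigma^2$. For real $r\in[0,\lambda]$ it follows that
\[
\partial_r\log|F(2i\lambda+r,2i\lambda-r)|=\re(g_2-g_1)\le-2m+12\lambda\sigma^2 .
\]
Integrating and using \eqref{eq:vertical},
\[
\log|F(\lambda+2i\lambda,-\lambda+2i\lambda)|\le-2\lambda m+16\lambda^2\sigma^2 .
\]
Finally, $|F(\lambda+iy,-\lambda+iy)|$ is nondecreasing in $y\ge0$, because
$\im(g_1+g_2)\ge0$. Hence the same bound holds for the logarithm of
$F(\lambda,-\lambda)=\|e^{-\lambda a(f)}\psi\|^2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aiz} M.~Aizenman, Geometric analysis of $\varphi^4$ fields and Ising
models, \emph{Commun. Math. Phys.} 86 (1982).
\bibitem{ALSSY} M.~Aizenman, E.~H.~Lieb, R.~Seiringer, J.~P.~Solovej, J.~Yngvason,
Bose--Einstein quantum phase transition in an optical lattice model,
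\emph{Phys. Rev. A} 70 (2004), 023612.
\bibitem{AGMS} A.~Anshu, D.~Gosset, K.~J.~Morenz Korol, M.~Soleimanifar, Improved
approximation algorithms for bounded-degree local Hamiltonians,
\emph{Phys. Rev. Lett.} 127 (2021), 250502.
\bibitem{BB} J.~Borcea, P.~Br\"and\'en, The Lee--Yang and P\'olya--Schur programs I,
\emph{Invent. Math.} 177 (2009).
\bibitem{BBL} J.~Borcea, P.~Br\"and\'en, T.~M.~Liggett, Negative dependence and the
geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem{BH} F.~G.~S.~L.~Brand\~ao, A.~W.~Harrow, Product-state approximations to
quantum states, \emph{Commun. Math. Phys.} 342 (2016).
\bibitem{BD} J.-B.~Bru, T.~C.~Dorlas, Exact solution of the infinite-range-hopping
Bose--Hubbard model, \emph{J. Stat. Phys.} 113 (2003).
\bibitem{FPP} S.~Farhat, D.~P\'erice, S.~Petrat, Ground state energy of the
Bose--Hubbard model with large coordination number with a polaron-type quantum de
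Finetti theorem, arXiv:2603.29562.
\bibitem{FFU} R.~Fern\'andez, J.~Fr\"ohlich, D.~Ueltschi, Mott transition in lattice
boson models, \emph{Commun. Math. Phys.} 266 (2006).
\bibitem{FWGF} M.~P.~A.~Fisher, P.~B.~Weichman, G.~Grinstein, D.~S.~Fisher, Boson
localization and the superfluid-insulator transition, \emph{Phys. Rev. B} 40
(1989), 546.
\bibitem{HL} O.~J.~Heilmann, E.~H.~Lieb, Theory of monomer-dimer systems,
\emph{Commun. Math. Phys.} 25 (1972).
\bibitem{KLS} T.~Kennedy, E.~H.~Lieb, B.~S.~Shastry, The XY model has long-range
order for all spins and all dimensions greater than one, \emph{Phys. Rev. Lett.} 61
(1988), 2582.
\bibitem{Knese} G.~Knese, Global bounds on stable polynomials, \emph{Complex Anal.
Oper. Theory} 13 (2019).
\bibitem{LSY} E.~H.~Lieb, R.~Seiringer, J.~Yngvason, Justification of $c$-number
substitutions in bosonic Hamiltonians, \emph{Phys. Rev. Lett.} 94 (2005), 080401.
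\bibitem{LS} E.~H.~Lieb, A.~D.~Sokal, A general Lee--Yang theorem for one-component
and multicomponent ferromagnets, \emph{Commun. Math. Phys.} 80 (1981).
\bibitem{MNW} N.~Mokrza\'nski, M.~Napi\'orkowski, J.~Wojtkiewicz, Ground state energy
of the dilute Bose--Hubbard gas on Bravais lattices, arXiv:2602.16566.
\bibitem{OAI} OpenAI, Ground-state condensation in the dilute hard-sphere gas,
preprint, September 2026, github.com/openai/math.
\bibitem{Slade} G.~Slade, \emph{The Lace Expansion and its Applications}, Lecture
Notes in Mathematics 1879, Springer, 2006.
\bibitem{SF} M.~Suzuki, M.~E.~Fisher, Zeros of the partition function for the
Heisenberg, ferroelectric, and general Ising models, \emph{J. Math. Phys.} 12 (1971).
\bibitem{Wei} D.~Wei, Generators of stability-preserving semigroups, spectral gaps,
and classical ground-state computation, arXiv:2609.26802.
\bibitem{WBGL} B.~Wong, S.~Bravyi, D.~Gosset, Y.~Liu, Lee--Yang tensors and
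Hamiltonian complexity, arXiv:2602.03605.
\end{thebibliography}

\end{document}
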